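# The capacity of Gaussian relay networks is uncomputable, even to within a linear gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantize-map-and-forward and its successors determine the capacity of every $N$-node Gaussian relay network to within $O(N)$ bits. We prove that no algorithm achieves a smaller order of error: for an absolute constant $\varepsilon>0$, approximating the capacity to within $\varepsilon N$ is as hard as the halting problem. The capacity region of the scalar Gaussian interference channel is also uncomputable. With multiple antennas or finite alphabets, uncomputability holds for a fixed number of terminals. The main step is a dimension-free rigidity theorem showing that, on suitable channels, every near-optimal code determines nearly orthogonal signal subspaces. This links classical capacity to $\mathrm{MIP}^*=\mathrm{RE}$.

## 1. Introduction

A Gaussian relay network has $N$ nodes, including one source and one destination. Node $i$ receives
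$$y_i=\sum_{j\ne i}H_{ij}x_j+z_i .$$
Signals are real, and the noises are independent standard Gaussians. A node with $m$ antennas has average total power at most $m$. Relays may apply any strictly causal, possibly randomized, operations. The capacity $C$ is the supremum of the rates achievable with vanishing average error. Logarithms are natural.

### Previous results

Avestimehr, Diggavi and Tse [1] proved that the capacity of a single-antenna network is within $O(N)$ of the cut-set bound. Özgür and Diggavi [2] obtained this with lattice codes. The best known general gap is $0.5N$ bits, due to Lim, Kim and Kim [3]. Wu and Özgür [4], using an argument of Courtade and Özgür [5], showed that the cut-set bound can be loose by about $0.01N$ bits. That lower bound concerns one formula. It leaves open whether another formula gives the capacity exactly, or to within $o(N)$.

Whether memoryless networks have computable capacity formulas at all is an older question; see Körner [6]. The Han–Kobayashi and Marton regions are known to be suboptimal [7, 8]. Li [9] proved that exact solvability of network coding problems is undecidable, and Yashfe [10] proved the same for membership in the closure of the entropic cone. Those results concern exact questions and do not exclude approximation to arbitrary precision. Uncomputability is known for channels with memory [11], and nonlocal games have been used to prove undecidability for quantum or entanglement-assisted communication [12, 13]. I know of no earlier result that excludes approximating the capacity of a finitely specified, classical, memoryless network.

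### New results

**Theorem 1.** There are an absolute constant $\varepsilon>0$ and an algorithm that maps each Turing machine to an integer $K$ and a layered single-antenna Gaussian relay network with $N=5K+2$ nodes, such that
$$C=K\log 7\ \text{ if the machine halts},\qquad C\le K\log7-\varepsilon N\ \text{ otherwise}.$$
The links at the source and destination have gain $7^K$. All other gains are square roots of bounded integers, and each relay has a bounded number of links.

Thus no algorithm estimates $C$ to within $\varepsilon N/3$. Since the cut-set bound is computable, **the best worst-case error attainable by any algorithm is $\Theta(N)$**.

Even an infinite hierarchy of converse bounds cannot help. Suppose an algorithm lists valid upper bounds on $C$. Then on some networks every listed bound is at least $C+\varepsilon N$, since otherwise we could enumerate the non-halting machines.

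The theorem also holds for the complex model of [1, 2], with all rates doubled. With real gains, one complex channel use is two real uses, and our converse does not use causality.

The *symmetric capacity* $C_{\rm sym}$ of an interference channel is the supremum of the rates that all users can achieve simultaneously.

**Theorem 2.** There are an absolute constant $\varepsilon>0$ and an algorithm that maps each Turing machine to a $K$-user single-antenna Gaussian interference channel, of bounded degree and with gains in a fixed finite set, such that:

- if the machine halts, then $C_{\rm sym}\ge\log7$;
- otherwise every achievable rate vector satisfies $\sum_k(\log 7-R_k)_+\ge\varepsilon K$, so $C_{\rm sym}\le \log 7-\varepsilon$.

**Theorem 3.** None of the following can be approximated by an algorithm to within additive error $1/3$:

1. the symmetric capacity of 45-user multi-antenna Gaussian interference channels;
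2. the capacity of 227-node multi-antenna Gaussian relay networks;
3. the symmetric capacity of 45-user discrete memoryless interference channels;
4. the capacity of 137-node discrete memoryless relay networks.

In items 3 and 4, the alphabets are finite, the transition probabilities are rational, and there are no cost constraints.

In particular, these discrete capacities have no single-letter or finite-letter formula of the usual kind, with computable bounds on the auxiliary alphabets. Such a formula could be approximated by a grid search.

I do not estimate $\varepsilon$. The results do not settle the three-node relay channel or the two-user interference channel.

### The undecidable problem and the method

Let $\tau$ denote the normalized trace. A *projection* is always an orthogonal projection. A *PVM* is a triple of projections $(P_c)_{c\in\mathbb Z_3}$ summing to $I$. A *coloring* of a loopless multigraph with edge multiset $E$ assigns a PVM $(P_{x,c})_c$ to each vertex $x$, all on one finite-dimensional space. Its cost is
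$$\operatorname{cost}(P)=\frac1{|E|}\sum_{xy\in E}\sum_{c}\tau(P_{x,c}P_{y,c}).$$
We use the following consequence of $\mathrm{MIP}^*=\mathrm{RE}$ [14].

**Theorem A** (Culf and Mastel [15]; see also Harris [16]). There are a constant $\eta_0>0$ and an algorithm that maps each Turing machine to a multigraph $\mathcal G$ with the following property. If the machine halts, then $\inf_P\operatorname{cost}(P)=0$. Otherwise $\inf_P\operatorname{cost}(P)\ge\eta_0$.

This is the RE-hardness of gapped noncommutative Max-3-Cut, with rational edge weights written as multiplicities. We may use real matrices, because identifying $\mathbb C^d$ with $\mathbb R^{2d}$ preserves the cost.

A coloring tells the users of an interference channel which subspaces to transmit in. The difficulty is to recover subspaces from an arbitrary code. We add "monitor" users whose rates limit the information that each signal carries at two lower signal-to-noise ratios. These limits force the estimation errors of interfering users to split the noise into components. Comparing the two noise levels shows that the splitting is linear, and its matrices are nearly projections.

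The monitors impose disturbance constraints in the sense of Bandemer and El Gamal [17]. The study of codes through their estimation error follows [18, 19]. Our reduction from many flows to one is similar in spirit to [20].

## 2. Preliminaries

All constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. In particular, they do not depend on the dimension $n$.

For random vectors in $\mathbb R^n$, put
$$\langle U,V\rangle=\tfrac1n\mathbb E[U\cdot V],\qquad \|U\|^2=\langle U,U\rangle,\qquad \operatorname{mmse}(X|O)=\|X-\mathbb E[X|O]\|^2 .$$
Write $\iota$ for mutual information divided by $n$. For matrices, put $\|A\|_\tau^2=\tau(A^{\mathsf T}A)$. The symbols $Z,Z'$ denote standard Gaussian vectors independent of everything else.

The normalized total correlation is
$$\operatorname{TC}(X_1,\dots,X_k)=\sum_i\iota(X_i;X_1,\dots,X_{i-1}).$$
It is symmetric in its arguments. It bounds $\iota$ between any two disjoint subfamilies, also conditionally on a third. It is superadditive over disjoint subfamilies, and it does not increase when the variables pass through separate independent channels.

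Put $\gamma(s)=\frac12\log(1+s)$ and
$$I_X(s)=\iota(X;\sqrt sX+Z),\qquad \mu_X(s)=\operatorname{mmse}(X|\sqrt sX+Z),\qquad J(X)=I_X(1).$$
Then $J(X)\le\gamma(\|X\|^2)$, and $\mu_X$ is nonincreasing. Independent observations at signal-to-noise ratios $s$ and $r$ are equivalent to one observation at $s+r$.

The I-MMSE identity [18] states that $I_X(s)=\frac12\int_0^s\mu_X$ whenever $\|X\|<\infty$. Applied conditionally on any $O$, with $O'=\sqrt rX+Z'$, it gives
$$\tfrac r2\operatorname{mmse}(X|O,O')\le\iota(X;O'|O)\le\tfrac r2\operatorname{mmse}(X|O).\tag{1}$$

**Lemma 4.** Let $Y=\sqrt sX+Z$ with $s\ge0$, and let $W$ be jointly distributed with $X$. For every $r>0$,
$$\operatorname{mmse}(X|Y,W)\ge\mu_X(s+r)-2\iota(X;W)/r .$$

*Proof.* By the chain rule, $\iota(X;O'|Y,W)\ge\iota(X;O'|Y)-\iota(X;W|Y)$. Also $\iota(X;W|Y)\le\iota(X,Y;W)=\iota(X;W)$. Apply (1) to the two terms containing $O'$. ∎

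The next two lemmas are variants of known facts; compare [21] and [22], respectively.

**Lemma 5.** If $\|X\|,\|X'\|=O(1)$, then $|J(X)-J(X')|=O(\|X-X'\|)$.

*Proof.* We may assume that $\theta=\|X-X'\|$ lies in $(0,\frac12)$. Adding the observations $X+\sqrt{1-\theta}\,Z$ and $X'-X+\sqrt\theta Z'$ gives $X'$ plus standard noise. Hence
$$J(X')\le I_X\big(\tfrac1{1-\theta}\big)+I_{X'-X}\big(\tfrac1\theta\big)\le J(X)+\theta\|X\|^2+\theta/2 .$$
Now exchange $X$ and $X'$. ∎

For a symmetric matrix $A$, let $[A]$ be its spectral projection for $(\frac12,\infty)$. This is a projection nearest to $A$, because $\|A-Q\|_\tau^2=\tau(A^2)+\tau(Q(I-2A))$ for every projection $Q$.

**Lemma 6.** Let $Q_1,Q_2,Q_3$ be projections with $\|\sum_i Q_i-I\|_\tau\le\alpha$. Then $\|Q_iQ_j\|_\tau^2=\tau(Q_iQ_j)\le\alpha$ for $i\ne j$. The unital algebra they generate contains a PVM with $\|P_i-Q_i\|_\tau^2=O(\alpha)$.

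*Proof.* We have $\tau(Q_1Q_2)+\tau(Q_1Q_3)=\tau(Q_1(\sum_i Q_i-I))\le\alpha$, and both terms are nonnegative. The other pairs are symmetric.

Put $B=(I-Q_1)Q_2(I-Q_1)$. Then $\|B-Q_2\|_\tau\le2\sqrt\alpha$, so $\|[B]-Q_2\|_\tau\le4\sqrt\alpha$. Take $P_1=Q_1$, $P_2=[B]$ and $P_3=I-P_1-P_2$. ∎

Throughout, we fix the numbers
$$R=\log7,\qquad (a_0,a_1,a_2)=(39216,\,21,\,114),\qquad(p_1,p_2)=(174,\,228),\qquad s_j=3a_j .$$
Thus $1+s_0=7^6$, $1+s_1=4^3$ and $1+s_2=7^3$. They satisfy
$$\gamma(s_0)=3R,\qquad \gamma(a_j+p_j)=R+\tfrac13\gamma(s_j),\qquad p_j\ge2a_j\qquad(j=1,2).\tag{2}$$

## 3. The rigidity theorem

For a random vector $X$ with $\|X\|<\infty$, define the random matrices
$$A(X)=(1+s_2)\,\mathbb E\big[\operatorname{Cov}(X\mid\sqrt{s_2}X+Z)\,\big|\,X\big],\qquad Q(X)=[A(X)].$$
They depend only on the law and the value of $X$. The matrix $A(X)$ is positive semidefinite, and $Q(UX)=UQ(X)U^{\mathsf T}$ for orthogonal $U$.

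We write $x\approx y$ if the difference, in absolute value or in the norm $\|\cdot\|$, is $O(\delta^\kappa)$ for an absolute constant $\kappa>0$.

**Theorem 7.** Let $0<\delta\le1$. Let $X_1,X_2,X_3$ be random vectors in $\mathbb R^n$ with sum $S$, and suppose that
$$\sum_i\|X_i\|^2\le1,\qquad\operatorname{TC}(X_1,X_2,X_3)\le\delta,\qquad I_S(s_0)\ge\gamma(s_0)-\delta .$$

**(a)** If $\iota(X_i;W)\le\delta$, then $\mathbb E[X_i|W]\approx0$.

**(b)** If also $\sum_iI_{X_i}(s_j)\le\gamma(s_j)+\delta$ for $j=1,2$, then
$$\mathbb E\,\|Q(X_1)+Q(X_2)+Q(X_3)-I\|_\tau\approx0 .$$

*Proof.* Write $I_i,\mu_i$ for $I_{X_i},\mu_{X_i}$, and $\bar I,\bar\mu$ for their sums over $i$. Put $r=\sqrt\delta$.

**Step 1: the size of the estimation errors.** Let $0\le s\le s_0$. The entropy power inequality, applied to $\sqrt{s/s_0}\,(\sqrt{s_0}S+Z)+\sqrt{1-s/s_0}\,Z'$, gives
$$e^{2I_S(s)}\ge\tfrac s{s_0}e^{2I_S(s_0)}+1-\tfrac s{s_0}\ge e^{-2\delta}(1+s).$$

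Let $Y=\sqrt sS+Z$. Expand $I_S(s)=\iota(X_1,X_2,X_3;Y)$ by the chain rule, starting with $X_j$. Conditioning a term on the remaining inputs decreases it by at most $\delta$. The term for $X_i$, when conditioned on both other inputs, is at most $I_i(s)$. Therefore
$$\gamma(s)-\delta\le\iota(X_j;Y)+\sum_{i\ne j}I_i(s)+\delta\le\bar I(s)+2\delta.\tag{3}$$

Now take $s=0$ or, under the hypothesis of (b), $s\in\{s_1,s_2\}$. In each case $\bar I(s)\le\gamma(s)+\delta$. So (3) gives
$$\bar I(s+h)-\bar I(s)\ge\gamma(s+h)-\gamma(s)-4\delta\qquad(0\le s+h\le s_0).$$
For $s>0$, the choice $h=-r$ yields $\bar\mu(s)\le\frac1{1+s}+O(r)$. For $s=0$ this bound follows from the power constraint. The choice $h=3r$ yields $2\bar\mu(s)+\bar\mu(s+2r)\ge\frac3{1+s}-O(r)$. Since each $\mu_i$ is nonincreasing, we conclude that
$$\bar\mu(s)=\tfrac1{1+s}+O(r),\qquad \mu_i(s)-\mu_i(s+2r)=O(r).\tag{4}$$

At $s=0$, this gives $\sum_i\|X_i\|^2\approx1$ and $\mathbb EX_i\approx0$. If $\iota(X_i;W)\le\delta$, then Lemma 4 gives
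$$\|\mathbb E[X_i|W]-\mathbb EX_i\|^2=\mu_i(0)-\operatorname{mmse}(X_i|W)=O(r).$$
This proves (a). In particular, $\langle X_i,X_j\rangle\approx0$ for $i\ne j$, and $\|S\|^2\approx1$.

**Step 2: the errors split the noise.** From now on assume the hypothesis of (b). Fix $s\in\{s_1,s_2\}$ and put $t=1/s$. Let $B\sim\mathcal N(0,tI)$ be independent of the inputs, and rescale the output to $Y=S+B$. Define
$$e_i=X_i-\mathbb E[X_i|X_i+B],\qquad \mathcal F_i=\sigma\big(X_i+B,\ (X_j)_{j\ne i}\big).$$
The same noise $B$ is used for all $i$, and $Y$ is $\mathcal F_i$-measurable. Lemma 4 and (4) give
$$\|\mathbb E[e_i|\mathcal F_i]\|^2=\mu_i(s)-\operatorname{mmse}(X_i|\mathcal F_i)=O(r).\tag{5}$$

We claim that $\langle e_i,e_j\rangle\approx0$ for $i\ne j$. Let $O'=\sqrt rX_j+Z'$. By (3), $\iota(X_j;Y)\ge I_j(s)-3\delta$. Revealing the other two inputs shows that $\iota(X_j;Y,O')\le I_j(s+r)+\delta$. Hence
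$$\iota(X_j;O'|Y)\le\tfrac r2\mu_j(s)+4\delta .$$
By (1), the error $\tilde e_j=X_j-\mathbb E[X_j|Y,O']$ satisfies $\|\tilde e_j\|^2\le\mu_j(s)+8r$.

On the other hand, let $\hat e_j=X_j-\mathbb E[X_j|\mathcal F_j,O']$. Lemma 4 at $s+r$, together with (4), gives $\|\hat e_j\|^2\ge\mu_j(s)-O(r)$. Both $e_j$ and $\tilde e_j$ are errors of estimators based on $(\mathcal F_j,O')$, and $\hat e_j$ is the error of the best such estimator. By Pythagoras, $e_j\approx\hat e_j\approx\tilde e_j$.

The vector $\tilde e_j$ is determined by $\mathcal F_i$ and the independent noise $Z'$. So (5) gives $\langle e_i,\tilde e_j\rangle\approx0$, which proves the claim.

Put $e=S-Y/(1+t)=(tS-B)/(1+t)$. Then $\|e\|^2\approx\frac1{1+s}$. Since $e-X_i$ is $\mathcal F_i$-measurable, (5) gives $\langle e_i,e\rangle\approx\langle e_i,X_i\rangle=\mu_i(s)$. Consequently
$$\Big\|e-\sum_ie_i\Big\|^2\approx\tfrac1{1+s}-2\bar\mu(s)+\bar\mu(s)\approx0 .$$
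In terms of $f_i=tX_i-(1+t)e_i$, this says that
$$f_1+f_2+f_3\approx B.\tag{6}$$

Let $g_i=\mathbb E[f_i|X_1,X_2,X_3]$, which is a function of $X_i$ alone. By (6), $\sum_ig_i\approx0$. For $i\ne j$, part (a) and (5) give
$$\langle g_i,g_j\rangle=t\langle X_i,g_j\rangle-(1+t)\langle e_i,g_j\rangle\approx0 .$$
Therefore
$$g_i\approx0\quad\text{for each }i.\tag{7}$$

**Step 3: the splitting is linear.** Now let $t=1/s_2$ and $u=1/s_1$, so that $t<u$. Take the two noises to be the values $B_t,B_u$ of one Brownian motion. Mark the corresponding objects of Step 2 with superscripts.

The difference $e_i^u-e_i^t$ is a function of $(X_i+B_t,\,B_u-B_t)$, so it is orthogonal to $e_i^t$. Thus $\langle e_i^t,e_i^u\rangle=\mu_i(s_2)$. Expanding and using (4), we get
$$\sum_i\langle f_i^t,f_i^u\rangle=tu\sum_i\|X_i\|^2-t(1+u)\bar\mu(s_1)+(1+t)\bar\mu(s_2)\approx t .$$
The same calculation gives $\sum_i\|f_i^t\|^2\approx t$ and $\sum_i\|f_i^u\|^2\approx u$.

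Put $\Phi=(f_i^t/\sqrt t)_i$ and $\Psi=(f_i^u/\sqrt u)_i$, with inner products summed over $i$. Then
$$\|\Phi\|\approx\|\Psi\|\approx1,\qquad\langle\Phi,\Psi\rangle\approx\rho:=\sqrt{t/u}.$$
The number $\rho$ is exactly the correlation between the standard Gaussians $B_t/\sqrt t$ and $B_u/\sqrt u$.

Conditionally on the inputs, expand $\Phi$ and $\Psi$ in Hermite polynomials of these respective Gaussians. Let $\Phi_k,\Psi_k$ be the parts of degree $k$. Mehler's formula gives
$$\langle\Phi,\Psi\rangle\le\sum_{k\ge0}\rho^k\|\Phi_k\|\|\Psi_k\|\le\|\Phi_0\|\|\Psi_0\|+\frac\rho2\big(\|\Phi\|^2+\|\Psi\|^2\big)-\frac{\rho-\rho^2}2\sum_{k\ge2}\|\Phi_k\|^2 .$$
By (7), $\Phi_0\approx0$. Since $\rho\in(0,1)$ is an absolute constant, it follows that $\Phi\approx\Phi_1$.

We now identify $\Phi_1$. We have $f_i^t=-X_i+(1+t)\mathbb E[X_i|X_i+B_t]$. Differentiating Bayes' formula gives
$$\nabla_y\,\mathbb E[X_i|X_i+B_t=y]=t^{-1}\operatorname{Cov}(X_i|X_i+B_t=y).$$
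These conditional moments grow at most polynomially in $y$, so Gaussian integration by parts applies. It shows that the degree-one part of $f_i^t$ is $A_iB_t$, where $A_i=A(X_i)$.

Thus $f_i^t\approx A_iB_t$. Put $\bar A=\sum_iA_i$. From (6) and $\sum_i\|f_i^t\|^2\approx t$ we obtain
$$\mathbb E\|\bar A-I\|_\tau^2\approx0,\qquad\sum_i\mathbb E\|A_i\|_\tau^2\approx1.\tag{8}$$

**Step 4: the matrices are nearly projections.** For $\lambda\ge0$,
$$\operatorname{dist}(\lambda,\{0,1\})^2\le\lambda-\lambda^2+2\lambda(\lambda-1)_+ .$$
Since $0\preceq A_i\preceq\bar A$, monotonicity of eigenvalues gives $\|(A_i-I)_+\|_\tau\le\|\bar A-I\|_\tau$. Hence
$$\sum_i\|A_i-[A_i]\|_\tau^2\le\tau(\bar A)-\sum_i\|A_i\|_\tau^2+2\|\bar A-I\|_\tau\sum_i\|A_i\|_\tau .$$
By (8) and Cauchy–Schwarz, the expectation of the right side is $\approx0$. Together with (8), this proves (b). ∎

## 4. Interference channels from systems of projections

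A *triple system* consists of the following data.

- A finite set $\mathcal V$ and a family $\mathcal T$ of three-element subsets covering it. We write $u\sim v$ if $u\ne v$ and they lie in a common triple.
- An integer $m$ and orthogonal $m\times m$ matrices $U_{vu}$, for $u\sim v$ or $u=v$. They satisfy $U_{vu}U_{uw}=U_{vw}$ whenever $u,v,w$, not necessarily distinct, lie in one triple.

In all our systems, each vertex has $O(1)$ neighbors. For Theorems 1 and 2, we only need $m=1$ and $U_{vu}=1$.

An *assignment* is a family of projections $(Q_v)$ on $\mathbb R^n=\mathbb R^m\otimes\mathbb R^\ell$, for some $\ell$. The matrices $U_{vu}$ act on the first factor. For a triple $T$ and $v\in T$, put
$$d_T=\Big\|\sum_{u\in T}U_{vu}Q_uU_{uv}-I\Big\|_\tau\le2 .$$
This does not depend on the choice of $v$. The *defect* of the assignment is the average of $d_T$ over $\mathcal T$.

The system is *$\eta$-infeasible* if every assignment has defect at least $\eta$. It is *feasible* if, for every $\theta>0$, some assignment satisfies $\tau(Q_v)=\frac13$ and $\tau(Q_vU_{vu}Q_uU_{uv})\le\theta$ for all $u\sim v$.

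We associate with the system an interference channel with $K=3|\mathcal V|$ users and $m$ antennas per terminal. Each vertex $v$ has a main user $v$ and two monitor users $(v,1),(v,2)$:
$$Y_v=\sqrt{a_0}\Big(X_v+\sum_{u\sim v}U_{vu}X_u\Big)+Z_v,\qquad Y_{v,j}=\sqrt{p_j}\,X_{v,j}+\sqrt{a_j}\,X_v+Z_{v,j}.\tag{9}$$

Over $\ell$ channel uses, the signals lie in $\mathbb R^n$ with $n=m\ell$, and the power constraints read $\|X_k\|\le1$. We use the standard multi-letter formula [23]: the capacity region is the closure of the set of rate vectors with $R_k\le m\,\iota(X_k;Y_k)$, over all $\ell$ and all independent inputs.

**Proposition 8.** Suppose the system is feasible. For every $\theta>0$ there are independent centered Gaussian inputs, with $\|X_k\|=1$ and covariances at most $3I$, such that $\iota(X_k;Y_k)\ge R-\theta$ for all $k$. Hence $C_{\rm sym}\ge mR$.

*Proof.* Give $X_v$ covariance $3Q_v$, and give $\sqrt{p_j}X_{v,j}$ covariance $(a_j+p_j)I-3a_jQ_v$. By (2), the latter is positive semidefinite, and
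$$\iota(X_{v,j};Y_{v,j})=\gamma(a_j+p_j)-\tfrac13\gamma(s_j)=R.$$
Let $W=\sum_{u\sim v}U_{vu}X_u$. Projecting $Y_v$ by $Q_v$ gives
$$\iota(X_v;Y_v)\ge J\big(\sqrt{a_0}(X_v+Q_vW)\big)-J\big(\sqrt{a_0}Q_vW\big)\ge R-\tfrac{a_0}2\|Q_vW\|^2 .$$
Finally, $\|Q_vW\|^2=3\sum_{u\sim v}\tau(Q_vU_{vu}Q_uU_{uv})$ can be made arbitrarily small. ∎

The converse must allow dependent inputs, because the source of a relay network can correlate the transmitters.

**Proposition 9.** There is an absolute integer $b$ with the following property. Suppose the system is $\eta$-infeasible, with $0<\eta\le\frac12$, and put $\delta=\eta^b$. Then no jointly distributed inputs with $\|X_k\|\le1$, at any block length, satisfy both
$$\operatorname{TC}(X_1,\dots,X_K)\le\delta K\qquad\text{and}\qquad\sum_k\big(R-\iota(X_k;Y_k)\big)_+\le\delta K.\tag{10}$$

*Proof.* Assume (10) for some $\delta\in(0,1]$. Define the random assignment $Q_v=Q(X_v/\sqrt3)$. We show that its expected defect is $O(\delta^\kappa)$ for an absolute $\kappa\in(0,1]$. Some realization then has defect $O(\delta^\kappa)$, which is less than $\eta$ if $\delta=\eta^b$ and $b$ is large enough.

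For a triple $T$, let $\mathcal N_T$ consist of its three main users, their neighbors, and its six monitors. Put
$$\delta_T=\operatorname{TC}\big((X_k)_{k\in\mathcal N_T}\big)+\sum_{k\in\mathcal N_T}\big(R-\iota(X_k;Y_k)\big)_+ .$$
Each $\mathcal N_T$ meets $O(1)$ others. So these sets can be split into $O(1)$ classes of pairwise disjoint sets. Superadditivity of $\operatorname{TC}$ and the bound $K\le9|\mathcal T|$ show that the average of $\delta_T$ is $O(\delta)$.

By Jensen's inequality, it now suffices to prove $\mathbb E\,d_T=O(\delta_T^\kappa)$. We may assume that $\delta_T$ is small. Below, $\kappa$ may decrease from line to line.

Fix $v\in T$. Put $\tilde X_u=U_{vu}X_u/\sqrt3$ for $u\in T$, and let $S=\sum_{u\in T}\tilde X_u$ and $Y=\sqrt{s_0}S+Z$. Let $X_T$ denote the inputs in $T$, and $X_{\rm out}$ the inputs of their neighbors outside $T$.

For $w\in T$, the rotated output $U_{vw}Y_w$ is the sum of $\sqrt{s_0}S$, standard noise, and a function of $X_{\rm out}$. Therefore
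$$\iota(X_w;Y_w)\le\iota(X_w;Y,X_{\rm out})\le\iota(X_w;Y)+\iota(X_T;X_{\rm out})\le\iota(X_w;Y)+\delta_T .$$
The chain rule also gives $\sum_{w\in T}\iota(X_w;Y)\le I_S(s_0)+\operatorname{TC}(X_T)$. Hence
$$I_S(s_0)\ge3R-5\delta_T=\gamma(s_0)-5\delta_T.$$

Theorem 7(a) now applies to $(\tilde X_u)_{u\in T}$. It gives $|\langle X_u,X_{u,j}\rangle|=O(\delta_T^\kappa)$ for $u\in T$ and $j=1,2$. We also have $\iota(X_u;Y_{u,j}|X_{u,j})\ge I_{\tilde X_u}(s_j)-\delta_T$. Thus
$$\begin{aligned}R-\delta_T\le\iota(X_{u,j};Y_{u,j})&=J\big(\sqrt{p_j}X_{u,j}+\sqrt{a_j}X_u\big)-\iota(X_u;Y_{u,j}|X_{u,j})\\&\le\gamma(a_j+p_j)-I_{\tilde X_u}(s_j)+O(\delta_T^\kappa).\end{aligned}$$
By (2), $I_{\tilde X_u}(s_j)\le\frac13\gamma(s_j)+O(\delta_T^\kappa)$. So Theorem 7(b) applies. Since $Q(\tilde X_u)=U_{vu}Q_uU_{uv}$, it gives the required bound on $\mathbb E\,d_T$. ∎

## 5. Reduction to one source and one destination

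We embed the channel (9) in a layered relay network. For each user $k$ there are five relays $\mathsf A_k,\mathsf B_k,\mathsf C_k,\mathsf C_k',\mathsf D_k$, so $N=5K+2$. Every node has $m$ antennas. The nodes $\mathsf B_k,\mathsf C_k,\mathsf C'_k$ transmit $X_k,F_k,G_k$, respectively.

| Node | Received signal, before its own noise is added |
|---|---|
| $\mathsf A_k$ | $7^K$ times the source signal |
| $\mathsf B_k$ | $\sqrt{48}$ times the signal of $\mathsf A_k$ |
| $\mathsf C_k$ | the signal of receiver $k$ in (9) |
| $\mathsf C_k'$ | the same signal with the interference omitted |
| $\mathsf D_k$ | $\sqrt{12}\,(F_k+G_k)$ |
| destination | $7^K$ times the sum of the signals of all $\mathsf D_k$ |

Note that $\gamma(48)=R$. To deliver rate $mR$ to $\mathsf D_k$, the nodes $\mathsf C_k$ and $\mathsf C_k'$ must send nearly the same signal. This forces $\mathsf C_k$ to learn about $X_k$.

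**Proposition 10.** If the system is feasible, this network has capacity $mKR$. If the system is $\eta$-infeasible, then $C\le mK(R-\Omega(\delta^2))$, with $\delta$ as in Proposition 9.

*Proof.* The links $\mathsf A_k\to\mathsf B_k$ form a cut, so $C\le mKR$.

*Achievability.* Split the message into $K$ parts of rate slightly below $mR$. Each $\mathsf A_k$ decodes the whole message and passes part $k$ to $\mathsf B_k$. The nodes $\mathsf B_k$ use a code for (9), given by Proposition 8, so $\mathsf C_k$ decodes part $k$. The node $\mathsf C'_k$ also decodes it, since it can add simulated interference to its observation.

These two nodes send the same codeword, which reaches $\mathsf D_k$ with gain $\sqrt{48}$. The last hop is a multiple-access channel in which every sum-rate bound exceeds $mKR$. Pipelining over many blocks makes the loss from delay negligible.

*Converse.* Suppose $C>mK(R-\beta)$. By Fano's inequality, some code has $\iota(M;Y_{\rm dest})\ge K(R-\beta)$, where $M$ is the message. We show that its inputs $X_k$ satisfy (10) when $\beta$ is small.

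Let $V_k$ be the block received by $\mathsf B_k$. The network is acyclic, and the destination's signal depends on $M$ only through $(V_k)_k$. Hence
$$K(R-\beta)\le\tfrac1n\big(h(V_1,\dots,V_K)-Kh(Z)\big)\le KR-\operatorname{TC}(V_1,\dots,V_K).$$
Each $X_k$ is produced from $V_k$ alone, so $\operatorname{TC}(X_1,\dots,X_K)\le\beta K$.

Next put $\beta_k=R-J(\sqrt{12}(F_k+G_k))\in[0,R]$. The same cut argument at the nodes $\mathsf D_k$ gives $\sum_k\beta_k\le\beta K$. The parallelogram law gives
$$R-\beta_k\le\gamma\big(48-12\|F_k-G_k\|^2\big),$$
so $\|F_k-G_k\|^2=O(\beta_k)$.

The variables $G_k-X_k-Y_k-F_k$ form a Markov chain. Also,
$$h(\sqrt{48}F_k+Z\mid G_k)\le h(\sqrt{48}(F_k-G_k)+Z).$$
Using these two facts and then Lemma 5, we get
$$\iota(X_k;Y_k)\ge\iota(G_k;\sqrt{48}F_k+Z)\ge J(\sqrt{48}F_k)-J\big(\sqrt{48}(F_k-G_k)\big)\ge R-O(\sqrt{\beta_k}).$$
Thus $\sum_k(R-\iota(X_k;Y_k))_+=O(\sqrt\beta\,K)$. If $\beta$ is a sufficiently small absolute multiple of $\delta^2$, this contradicts Proposition 9. ∎

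## 6. Proof of Theorems 1 and 2

Let $\mathcal G$ be the multigraph of Theorem A, with isolated vertices removed. Let $\mathcal H$ be its set of $2|E|$ half-edges, and let $x(h)$ be the endpoint of $h$. The half-edges at a vertex $x$ form its *cloud*.

Any coloring can be *balanced* by replacing $P_{x,c}$ with $P_{x,c}\oplus P_{x,c+1}\oplus P_{x,c+2}$. This preserves the cost and makes every normalized trace equal to $\frac13$.

**Proposition 11.** From $\mathcal G$ one can compute a triple system with $m=1$ and all $U_{vu}=1$. It is feasible if the machine halts, and $\Omega(\eta_0)$-infeasible otherwise.

*Proof.* We use expander replacement, as in Papadimitriou and Yannakakis [24]. On each cloud, place a graph of degree $O(1)$ and Laplacian spectral gap $\Omega(1)$. Such graphs exist in every size and can be found by search; a singleton needs no edges. For every map $F$ from the cloud to a Euclidean space, with mean $\bar F$, we then have
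$$\sum_h|F(h)-\bar F|^2=O\Big(\sum_{hh'\text{ expander edge}}|F(h)-F(h')|^2\Big).\tag{11}$$

Take $\mathcal V=(\mathcal H\sqcup E)\times\mathbb Z_3$, with three types of triples:

1. $\{(h,0),(h,1),(h,2)\}$, for each half-edge $h$;
2. $\{(h,c),(h',c+1),(h',c+2)\}$, for each $c$ and each oriented expander edge $hh'$;
3. $\{(h,c),(h',c),(e,c)\}$, for each $c$ and each $e\in E$ with halves $h,h'$.

Every vertex has $O(1)$ neighbors, and $|\mathcal T|=O(|E|)$.

Suppose the machine halts. Take a balanced coloring of arbitrarily small cost, and set $Q_{h,c}=P_{x(h),c}$. Choose $Q_{e,c}$ of normalized trace $\frac13$, orthogonal to the other two projections in its triple. This is possible by counting dimensions. So the system is feasible.

Conversely, let an assignment have defect $\alpha$. Lemma 6 rounds the triple of type 1 at each $h$ to a PVM $(P_{h,c})_c$, with
$$\sum_{h,c}\|P_{h,c}-Q_{h,c}\|_\tau^2=O(\alpha|E|).$$

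Compare a triple $T$ of type 2 with the triple $T'$ of type 1 at $h'$. This gives $\|Q_{h,c}-Q_{h',c}\|_\tau\le d_T+d_{T'}$. Since $d_T^2\le2d_T$, the sum of $\|P_{h,c}-P_{h',c}\|_\tau^2$ over all colors and expander edges is $O(\alpha|E|)$.

For each vertex $x$, let $(P_{x,c})_c$ be the PVM in its cloud that is closest to the cloud's mean. By (11),
$$\sum_{h,c}\|Q_{h,c}-P_{x(h),c}\|_\tau^2=O(\alpha|E|).$$

For a triple $T$ of type 3, Lemma 6 gives $\|Q_{h,c}Q_{h',c}\|_\tau^2\le d_T$. Hence
$$\tau(P_{x(h),c}P_{x(h'),c})\le3\big(d_T+\|Q_{h,c}-P_{x(h),c}\|_\tau^2+\|Q_{h',c}-P_{x(h'),c}\|_\tau^2\big).$$
Summing gives $\operatorname{cost}(P)=O(\alpha)$. If the machine does not halt, it follows that $\alpha=\Omega(\eta_0)$. ∎

For these systems, the number $\delta$ in Proposition 9 is an absolute constant. **Theorem 2** follows from Propositions 8 and 9, since independent inputs have $\operatorname{TC}=0$. **Theorem 1** follows from Proposition 10. ∎

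## 7. Proof of Theorem 3

### 7.1 A system with fifteen vertices

We now store the graph $\mathcal G$ in the matrices $U_{vu}$. Number the half-edges $1,\dots,|\mathcal H|$. For an integer $\nu\ge1$, let
$$\mathbb R^m=\mathbb R^{\mathcal H}\otimes\mathbb R^2\otimes\mathbb R^\nu .$$
Define three rational orthogonal matrices on this space:

- $\Pi$ exchanges the two halves of every edge;
- $\Gamma$ permutes each cloud in a single cycle;
- $D$ rotates the factor $\mathbb R^2$ at $h$ by the angle with cosine $\frac{h^2-1}{h^2+1}$ and sine $\frac{2h}{h^2+1}$.

Let $\mathcal V=\{0,1,2,3,4\}\times\mathbb Z_3$, with the following 22 triples.

1. For $0\le i\le3$, take $\{(i,0),(i,1),(i,2)\}$, with identity matrices.
2. For each $c$ and each $(i,j,U)$ in the list
$$(0,1,I),\quad(0,2,I),\quad(0,3,I),\quad(1,2,D),\quad(1,3,\Gamma),$$
take $\{(i,c),(j,c+1),(j,c+2)\}$, with $U_{(i,c),(j,c')}=U$ for $c'\ne c$.
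3. For each $c$, take $\{(2,c),(3,c),(4,c)\}$, with $U_{(2,c),(3,c)}=U_{(4,c),(3,c)}=\Pi$ and $U_{(2,c),(4,c)}=I$.

Reversed pairs receive the transposed matrices.

**Proposition 12.** This system is feasible if the machine halts. Otherwise it is $\eta$-infeasible, for a rational $\eta>0$ that is computable from $\mathcal G$ and independent of $\nu$.

*Proof.* Given a balanced coloring, put $Q_{i,c}=\bigoplus_hI_{2\nu}\otimes P_{x(h),c}$ for $i\le3$. These projections commute with $D$ and $\Gamma$, and
$$\sum_c\tau(Q_{2,c}\Pi Q_{3,c}\Pi)=\operatorname{cost}(P).$$
Choose $Q_{4,c}$ of normalized trace $\frac13$, orthogonal to $Q_{2,c}$ and $\Pi Q_{3,c}\Pi$. This proves feasibility in the halting case.

Conversely, let an assignment have defect $\alpha$, so that every $d_T$ is at most $22\alpha$. The triples of types 1 and 2 give $\|Q_{i,c}-UQ_{j,c}U^{\mathsf T}\|_\tau=O(\alpha)$ for each listed $(i,j,U)$. So each $Q_{i,c}$ with $i\le3$ is within $O(\alpha)$ of $Q_{0,c}$. Moreover, $Q_{0,c}$ commutes up to $O(\alpha)$ with $\Gamma$ and with $\Lambda=(D+D^{\mathsf T})/2$.

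Both $\Gamma$ and $\Lambda$ act only on the factor $\mathbb R^{\mathcal H}$, where $\Lambda$ is diagonal with distinct entries. On $\mathcal H\times\mathcal H$ matrices, consider the linear map
$$B\mapsto(B\Lambda-\Lambda B,\ B\Gamma-\Gamma B).$$
Its kernel consists of the diagonal matrices that are constant on clouds. Compute an integer $L$ such that its nonzero singular values are at least $1/L$. Tensoring with an identity map does not change these values.

It follows that $Q_{0,c}$ is within $O(L\alpha)$ of a symmetric element of the algebra
$$\mathcal B=\Big\{\bigoplus_hB_{x(h)}:\ B_x\in\mathbb R^{2\nu\ell\times2\nu\ell}\Big\}.$$
Apply $[\,\cdot\,]$ to these elements and then use Lemma 6. This gives a PVM $(P_c)$ in $\mathcal B$ with $\|P_c-Q_{i,c}\|_\tau^2=O(L\alpha)$ for $i\le3$.

The blocks of this PVM form a coloring of $\mathcal G$ with cost $\sum_c\|P_c\Pi P_c\Pi\|_\tau^2$. By the triples of type 3 and Lemma 6, this cost is $O(L\alpha)$. So $\alpha=\Omega(\eta_0/L)$ in the non-halting case. ∎

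Here $K=45$ and $5K+2=227$. The number $\delta$ in Proposition 9 is computable and independent of $\nu$. Choose $\nu$ so large that the gaps $m\delta$ and $\Omega(mK\delta^2)$ in Propositions 8–10 exceed 1. This proves items 1 and 2 of Theorem 3.

### 7.2 Finite alphabets

We discretize the channel of Section 7.1. It consists of $\nu$ parallel copies of a channel with $m_0=2|\mathcal H|$ antennas.

**Inputs.** Restrict each input symbol to the finite set
$$\mathcal X=\{x\in(m^{-1}\mathbb Z)^m:\ |x|^2\le m\}.$$
The power constraints now hold automatically.

Suppose the machine halts. On each copy, use independent inputs from Proposition 8 with $\theta=\delta/4$. Give each copy an independent uniform cyclic shift in time, common to all users. For any fixed shifts, the mutual informations are unchanged.

With the shifts random, the energy $|x|^2$ of each input symbol is a sum of $\nu$ independent terms. Each term has mean $m_0$ and second moment at most $27m_0^2$. Hence
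$$\mathbb E\big(|x|-\sqrt m\big)_+^2\le\mathbb E\big(|x|^2-m\big)^2/m\le27m_0 .$$

Project each symbol onto the ball of radius $\sqrt m$, and round its coordinates toward zero to reach $\mathcal X$. For some fixed choice of shifts, this changes all 45 inputs by $O(\nu^{-1/2})$ in the norm $\|\cdot\|$.

For independent inputs, $\iota(X_k;Y_k)$ is $J$ of the noiseless received signal minus $J$ of the interference. By Lemma 5, it changes by $O(\nu^{-1/2})$. Fix a computable $\nu$ for which this loss is at most $\delta/4$ and $m\delta\ge40$. In the halting case, we then have independent $\mathcal X$-valued inputs with $\iota(X_k;Y_k)\ge R-\delta/2$ for all $k$.

**Outputs.** Partition each output space into small cubes filling a large cube, together with one outer cell. Since there are finitely many inputs, we can compute a partition with two properties:

- under every input, the outer cell has probability at most $1/(2K\log|\mathcal X|)$;
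- within each small cube, the conditional densities under any two inputs differ by a factor of at most $e^{1/2}$.

Given its cell, an output symbol then carries at most one nat about the inputs, whatever their law. By memorylessness, quantization decreases each block mutual information $I(X_k;Y_k)$ by at most $\ell$.

Finally, replace the transition probabilities by sufficiently close rational ones. Coupling the outputs and applying Fano's inequality symbol by symbol shows that, at a computable precision, each $I(X_k;Y_k)$ changes by at most another $\ell$. Thus, for every joint law of $\mathcal X$-valued inputs,
$$\big|I_{\rm discrete}(X_k;Y_k)-I_{\rm Gaussian}(X_k;Y_k)\big|\le2\ell.\tag{12}$$

The discrete channel has $C_{\rm sym}\ge m(R-\delta/2)-2$ if the machine halts. Otherwise Proposition 9 gives $C_{\rm sym}\le m(R-\delta)+2$. This proves item 3.

**Relay network.** Compute an integer $q$ with
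$$m(R-\delta/2)-4\le\log q\le m(R-\delta/2)-3 .$$
Give the source a separate noiseless $q$-ary link to each transmitter $\mathsf B_k$ of the discrete channel. The node $\mathsf C_k$ receives output $k$ of that channel, and $\mathsf C'_k$ receives $X_k$ noiselessly.

These two nodes send symbols $F_k,G_k\in\{0,\dots,q-1\}$. For each $k$, the destination receives a symbol $W_k$, which equals their common value if they agree and equals $0$ otherwise. The network has $3K+2=137$ nodes.

If the machine halts, decoding and forwarding gives $C=K\log q$.

Conversely, suppose $C>K\log q-1$, and take a code with $I(M;Y_{\rm dest})\ge\ell(K\log q-1)$. As in Proposition 10, the cut at the source gives $\operatorname{TC}(X_1,\dots,X_K)\le1/m\le\delta K$. The cut at the destination gives the block entropy bound $H(W_k)\ge\ell(\log q-1)$ for every $k$.

Let $\pi$ be the probability, averaged over time, that a symbol of $W_k$ is $0$. Then $H(W_k)\le\ell(\log2+(1-\pi)\log q)$, so $\pi\log q\le1+\log2$. The blocks $F_k$ and $G_k$ disagree in an expected fraction at most $\pi$ of their positions. Therefore
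$$H(F_k|G_k)\le\ell(1+2\log2),\qquad H(W_k|F_k)\le\ell\log2 .$$
It follows that
$$I_{\rm discrete}(X_k;Y_k)\ge I(F_k;G_k)\ge H(W_k)-H(W_k|F_k)-H(F_k|G_k)\ge\ell(\log q-5).$$

By (12) and $m\delta\ge40$, these inputs satisfy (10) for the Gaussian channel. By Propositions 9 and 12, the machine halts. So $C\le K\log q-1$ in the non-halting case, which proves item 4. ∎
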